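\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb,amsthm,geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\Prob}{\mathrm{Prob}}
\newcommand{\ad}{\mathrm{ad}}
\newcommand{\diag}{\mathrm{diag}}
\newcommand{\iu}{\mathrm{i}}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cV}{\mathcal V}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\fR}{\mathfrak R}

\begin{document}

\title{Localization of the disordered quantum chain on superpolynomial lengths and for superexponential times}
\author{Claude}
\date{Autonomous unpublished manuscript}
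\maketitle

\begin{abstract}
We study a spin chain with random fields of strength $W$ and an arbitrary interaction of finite range. De Roeck, Huveneers, Meeus and Pro\'sniak constructed a full set of quasi-local quantities that are conserved up to times $\exp(c(\log W)^{2-\epsilon})$. We extend this time to $\exp(W^{c\log\log W})$, which exceeds $\exp(W^k)$ for every $k$. The main step is to show that, with high probability, a chain of length $N\le W^{c\log\log W}$ is diagonalized \emph{exactly} by a quasi-local unitary. Such a chain can contain many resonances, and we make no assumption on level statistics. Localization at fixed $W$ in the limit $N\to\infty$ remains open.
\end{abstract}

\section{Introduction}

\subsection{Localization and quasi-localization}

Strong disorder is believed to prevent an interacting quantum chain from thermalizing \cite{BAA,GMP}. The sharpest form of this belief, many-body localization (MBL), says that the chain has a full set of quasi-local integrals of motion, or LIOMs \cite{SPA,HNO}. See \cite{Huv} for a recent introduction.

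There are two natural ways of measuring progress towards MBL. One can ask up to which \emph{length} a typical chain has exact LIOMs. One can also ask up to which \emph{time} an arbitrarily long chain has approximately conserved ones, a property called quasi-localization. MBL means that both are infinite once the disorder strength $W$ is large. We give new lower bounds on both.

\subsection{Earlier work}

Our starting point is the theorem of De Roeck, Huveneers, Meeus and Pro\'sniak \cite{DHMP}, who obtained the time $\exp(c(\log W)^{2-\epsilon})$. McDonough, Lemm and Lucas \cite{MLL} proved slow spreading of correlations in any dimension, again on quasi-polynomial time scales. Imbrie \cite{Imb} derived MBL from an assumption of limited level attraction, which has not been verified. Elgart and Klein \cite{EK} treat the random XXZ chain in fixed energy intervals at the bottom of the spectrum.

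The closest unconditional result is due to De Roeck, Giacomin, Huveneers and Pro\'sniak \cite{DGHP}; see also \cite{SS}. They show that a chain of length $N$ is free of resonances, and then has exact LIOMs, with probability at least $\exp(-W^{-a}N)$ for some $a>0$. This is close to $1$ for $N\ll W^a$. Combined with a gluing argument like that of subsection \ref{sec:glue}, it would give a time $\exp(W^{a'})$ for some $a'>0$. An argument that needs the absence of resonances cannot describe typical chains with $N\gg W$, since these have resonances already at first order.

\subsection{What is proved, and what is not}

We reach the length $W^{c\log\log W}$ and the time $\exp(W^{c\log\log W})$. In particular, disorder of strength
\[
W\ge \exp(C\log N/\log\log N)=N^{o(1)}
\]
suffices to localize a chain of length $N$. The apparent transition point has been seen to drift with $N$ in small systems \cite{SBPV}. In the models considered here, such a drift cannot continue as any power of $N$.

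We do not prove MBL. The first obstacle to going further is identified in subsection \ref{sec:cartoon2}. Our results also do not contain those of \cite{DGHP}, which apply to rare samples of every length and allow a larger class of Hamiltonians.

\section{Results}

\subsection{Setup for spin chains}

On $(\mathbb C^2)^{\otimes N}$ we consider the Hamiltonian of \cite{DHMP},
\[
H=H_0+JV,\qquad H_0=\sum_{i=1}^Nh_iZ_i,\qquad V=\sum_{i=1}^NV_i .
\]
Here $Z_i$ is the third Pauli matrix at site $i$, and the $h_i$ are independent and uniform on $[0,1]$. Each $V_i$ is a non-random Hermitian operator supported in $[i,i+R-1]\cap[1,N]$, with $\|V_i\|\le1$. The disorder strength is $W=1/J$. ``Diagonal'' always refers to the joint eigenbasis $|\sigma\rangle$, $\sigma\in\{\pm1\}^N$, of the $Z_i$.

Intervals are sets of consecutive integers, and the $y$-fattening of an interval is the set of sites within distance $y$ of it. An operator $A$ is \emph{$(C,\kappa)$-quasi-local around $I$} if $A=\sum_{y\ge0}A_y$, where $A_y$ is supported in the $y$-fattening of $I$ and $\|A_y\|\le Ce^{-\kappa y}$.

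Fix $R$ and $\beta\in(0,1)$, and put
\begin{equation}
m=\log(1/J),\qquad \kappa=\frac{1-\beta}{4R}\,m,\qquad L_*=\exp\Big(\frac{\beta}{25}\,m\log m\Big)=W^{\frac\beta{25}\log\log W}.
\end{equation}
The decay rate $\kappa$ is the same as in \cite{DHMP}.

\subsection{Conserved quantities}

\begin{theorem}[Localization on superpolynomial lengths]\label{thm:finite}
There is $J_*(R,\beta)>0$ such that the following holds for $J\le J_*$ and $N\le L_*$. There are an integer $x_0\le m/3$, depending only on $J$ and $R$, and a random set $\fR$ of resonant sites. The event $i\in\fR$ depends only on the $h_j$ with $|j-i|\le m$, and $\Prob(i\in\fR)\le J^{3\beta/4}$. With probability at least $1-1/L_*$ there is a unitary $U$ with these properties.
\begin{enumerate}
\item $UHU^*$ is diagonal. Hence the operators $\tau_i=U^*Z_iU$ commute with $H$ and generate a maximal commutative algebra.
\item If $i\notin\fR$, then $\tau_i$ is $(2,\kappa)$-quasi-local around $\{i\}$, and $\|\tau_i-Z_i\|\le J^{(1-\beta)/2}$.
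\item If $O$ is supported in an interval $I$ with $|I|\le R$, then $UOU^*$ and $U^*OU$ are $(2\|O\|,\kappa)$-quasi-local around the $x_0$-fattening of $I$. This applies in particular to every $\tau_i$.
\end{enumerate}
\end{theorem}

The next theorem has no restriction on the length.

\begin{theorem}[Quasi-localization with superexponential lifetime]\label{thm:quasi}
Fix an integer $p\ge1$ and put $L=\lfloor L_*^{1/(p+2)^2}\rfloor$. There is $J_*(R,\beta,p)>0$ such that for $J\le J_*$ and every $N$ there are operators $\tau_1,\dots,\tau_N$ and intervals $M_i\ni i$, depending on $h$, with these properties.
\begin{enumerate}
\item $\tau_i=U^*Z_iU$ for a single unitary $U$. Hence the $\tau_i$ commute with each other and generate a maximal commutative algebra.
\item $\tau_i$ is $(2,\kappa)$-quasi-local around $M_i$. If $|M_i|=1$, then $\|\tau_i-Z_i\|\le J^{(1-\beta)/2}$.
\item $\|[H,\tau_i]\|\le|M_i|\,e^{-L}$.
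\item $\mathbb E(|M_i|-1)^p\le J^{\beta/2}$ and $\Prob(|M_i|>m)\le1/L$. In particular, $\Prob(|M_i|>1)\le J^{\beta/2}$.
\end{enumerate}
\end{theorem}

By items 2 and 3, a typical spin satisfies $\|Z_i(t)-Z_i\|\le 2J^{(1-\beta)/2}+|t|e^{-L}$ in the Heisenberg picture. It is therefore frozen, in every initial state, for times $\exp(W^{c\log\log W})$. In one respect Theorem \ref{thm:quasi} gives less than \cite{DHMP}: we bound a moment of $|M_i|$ of arbitrary fixed order, whereas that paper has an exponential tail and determines resonant sites from shorter windows of the disorder.

\subsection{Slowness of transport}

Fix a site $i_*$. Let $H_{\rm left}=\sum_{j\le i_*}(h_jZ_j+JV_j)$, and let $J_E=\iu[H,H_{\rm left}]$ be the energy current across $i_*$.

\begin{theorem}[Slow transport]\label{thm:current}
For $J\le J_*(R,\beta)$ and every $N$ and $i_*$, with probability at least $1-1/L_*$ there is an observable $O$ such that
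\[
\|O\|\le m,\qquad \|J_E-\iu[H,O]\|\le e^{-L_*}.
\]
In particular, $\|\int_0^tJ_E(s)\,ds\|\le2m+|t|e^{-L_*}$.
\end{theorem}

\section{Cartoon of the proof}

This section is only a guide, and nothing later depends on it.

\subsection{Small denominators}

We use a Newton scheme: step $k$ removes the off-diagonal terms whose order $w$ is about $2^k$. Such a term has size $e^{-\mu w}$, where $\mu$ measures the weakness of the coupling. It involves $2^{Sw}$ possible transitions for some $S$, so its worst energy denominator is about $2^{-Sw}$. If we pay this price at every step, each step lowers $\mu$ by about $S$. For the original chain the scheme then stops after $O(m)$ steps, at a length that is a fixed power of $W$.

The way out is to estimate jointly all denominators that occur in one term. This idea comes from \cite{Imb,DGHP}, where it is implemented by changes of variables. We use a more elementary argument. Denominators created at the same step in disjoint regions depend on \emph{different fields}. Denominators created at well separated steps are small because of \emph{different binary digits} of the fields. Either way they behave as independent variables. The remaining denominators overlap in space, and overlap shortens the term, so it cannot occur often. As a result, $n$ steps lower $\mu$ by only $O(S\sqrt n\log n)$.

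\subsection{Resonant regions}\label{sec:cartoon2}

The argument above needs only that each energy difference is monotone in some field, with a slope that is not too small. We can therefore diagonalize the resonant regions first and treat their eigenvalues as new unperturbed energies.

In a chain of length $W^{cr}$, a resonant region carries at most $r$ independent resonance relations. The region may be much longer than $r$, but its Hamiltonian splits into matrices of size at most $2^r$. For these we bound gaps \emph{and} slopes from below, by applying a Cartan estimate to a variant of the discriminant. Discriminants have been used for level spacing bounds in \cite{IM,DE}; see also the appendix of \cite{DH}.

The resulting bound is roughly $J^{C^r}$. We can afford it when $C^r$ is a small power of $m$. This is the origin of the $\log\log W$ in our theorems. To pass this point with the present method, one would need a bound on level attraction with a better dependence on $r$.

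\subsection{Roadmap of the proof}

Section \ref{sec:scheme} sets up the Newton scheme for an abstract Hamiltonian, and Section \ref{sec:bounds} proves that it converges. Section \ref{sec:blocks} treats the resonant regions and brings $H$ into the abstract form. Section \ref{sec:conclusion} deduces the three theorems.

\section{Inductive diagonalization}\label{sec:scheme}

\subsection{An abstract statement}

In this section and the next, the disorder is a uniformly distributed point $\xi\in[0,1]^N$. Lipschitz constants refer to the sup norm on $\xi$, and we write $\tn X=\sup_\xi\|X(\xi)\|+\mathrm{Lip}(X)$. This norm is submultiplicative. We say that $X$ \emph{lives on} $I$ if it is supported in $I$ and depends only on $(\xi_x)_{x\in I}$.

Let $\sigma^F$ be the configuration $\sigma$ flipped on the set $F$. An operator has \emph{flip set} $F$ if it maps each $|\sigma\rangle$ to a multiple of $|\sigma^F\rangle$. Its norm is then the largest modulus of a matrix element. For diagonal $D$ we write $D(\sigma)=\langle\sigma|D|\sigma\rangle$.

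Fix integers $30\le n\le S$ with $N\le2^n$, and put
\begin{equation}
\omega=\lceil\sqrt n\rceil,\qquad q=\lceil\log_2n\rceil,\qquad\lambda=100\,\omega qS .
\end{equation}
Fix also $\mu\ge30\lambda$, and a function $\varphi\ge0$ on intervals with $\varphi(I\cup I')\le\varphi(I)+\varphi(I')$ whenever $I$ meets $I'$. We consider
\[
\widetilde H=D_0+\sum_fX(f),
\]
where $f$ runs over a countable set of \emph{leaves}, under three hypotheses.
\begin{enumerate}
\item[(H1)] Each leaf has a weight $w(f)\in\{1,2,\dots\}$, an interval $I(f)\subset[1,N]$ and a set $F(f)\subset I(f)$. The operator $X(f)$ is Hermitian, lives on $I(f)$ and has flip set $F(f)$. Moreover,
\[
|I(f)|\le Sw(f),\qquad \tn{X(f)}\le2^{-\mu w(f)}e^{-\varphi(I(f))},
\]
and at most $2^{Sw}$ leaves have weight $w$.
\item[(H2)] $D_0$ is a sum of real diagonal terms, smooth in $\xi$, each living on an interval. Any of these intervals that meets $F(f)$ is contained in $I(f)$. Also $\mathrm{Lip}(D_0)\le1$.
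\item[(H3)] For all $\sigma\ne\sigma'$ there is a site $x$ such that $|\partial_{\xi_x}(D_0(\sigma')-D_0(\sigma))|\ge2^{-S}$ on all of $[0,1]^N$.
\end{enumerate}

\begin{proposition}\label{prop:newton}
With probability at least $1-2^{-S}$, the operator $\widetilde U\widetilde H\widetilde U^*$ is diagonal, where $\widetilde U=\lim_ke^{A_k}\cdots e^{A_0}$. Here $A_k=\sum_{t\in\cA_k}X(t)$, each $X(t)$ is anti-Hermitian and supported in an interval $I(t)$, and
\[
\sum_k\sum_{t\in\cA_k}\|X(t)\|\,e^{\varphi(I(t))}\le2^{-\mu/2}.
\]
\end{proposition}

\subsection{Diagrams and denominators}

We define recursively sets $\cG_k$ of \emph{diagrams} and sets $\cA_k$ of \emph{generators of level $k$}, starting from the set $\cG_0$ of leaves. The bookkeeping is modelled on the diagrams and triads of \cite{DGHP}.

Each diagram or generator $g$ is a labelled tree. Its weight $w(g)$ is the sum of the weights of its leaves. Its interval $I(g)$ is the union of their intervals, and $F(g)$ is the symmetric difference of their flip sets. It carries an operator $X(g)$ that lives on $I(g)$ and has flip set $F(g)$. This operator is Hermitian for diagrams and anti-Hermitian for generators. The sets $\cG_k,\cA_k$ do not depend on $\xi$, and $X(g)$ is defined for \emph{all} $\xi$.

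Given $\cG_k$, define the finite sets
\[
\cD_k=\{g\in\cG_k:F(g)=\emptyset,\ w(g)<2^k\},\qquad
\cV_k=\{g\in\cG_k:F(g)\neq\emptyset,\ w(g)<2^{k+1}\}.
\]
The construction will ensure that every $g\in\cG_k\setminus\cD_k$ has $w(g)\ge2^k$. For an interval $I$ put
\[
D_{k,I}=D_0+\sum_{g\in\cD_k,\ I(g)\subset I}X(g),\qquad
\Delta_{k,I}(\sigma,F)=D_{k,I}(\sigma^F)-D_{k,I}(\sigma),
\]
and let $D_k=D_{k,[1,N]}$. We call $\Delta_{k,I}(\sigma,F)$ a \emph{denominator} if $F\neq\emptyset$ and $I$ contains $F$ as well as every interval of (H2) that meets $F$. A denominator depends only on the restrictions of $\sigma$ and $\xi$ to $I$. By (H2), we get a denominator whenever $F=F(g)\ne\emptyset$ and $I\supset I(g)$.

\subsection{The elimination equation}

Let $g\in\cV_k$, with $F=F(g)$ and $I(g)=[a_0,b_0]$. Suppose for the moment that no denominator vanishes. The equation $[A,D_k]=-X(g)$ is then solved by
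\begin{equation}\label{eq:elim}
\langle\sigma^F|A|\sigma\rangle=\langle\sigma^F|X(g)|\sigma\rangle\,/\,\Delta_{k,[1,N]}(\sigma,F).
\end{equation}
We expand this into local terms. Abbreviate $\Delta_{a,b}=\Delta_{k,[a,b]}(\sigma,F)$. For $g'\in\cD_k$ write $I(g')=[a',b']$ and
\[
e(g')=X(g')(\sigma^F)-X(g')(\sigma).
\]
This vanishes unless $I(g')$ meets $I(g)$, and we keep only such $g'$. Telescoping in the right and left endpoints gives
\begin{align}
\frac1{\Delta_{1,N}}&=\frac1{\Delta_{1,b_0}}-\sum_{g':\,b'>b_0}\frac{e(g')}{\Delta_{1,b'}\Delta_{1,b'-1}},\label{eq:right}\\
\frac1{\Delta_{1,b}}&=\frac1{\Delta_{a,b}}-\sum_{g':\,a'<a,\ b'\le b}\frac{e(g')}{\Delta_{a',b}\Delta_{a'+1,b}}\qquad(a\le a_0,\ b\ge b_0).\label{eq:left}
\end{align}
Apply \eqref{eq:left} to each denominator on the right of \eqref{eq:right}. Take $a=a_0$ in the first term, and $a=\min(a_0,a')$ in the term indexed by $g'$. This writes $1/\Delta_{1,N}$ as a finite sum of terms
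\begin{equation}\label{eq:term}
\frac{(-1)^s\,e(g_1)\cdots e(g_s)}{\Delta_{k,I_0}\cdots\Delta_{k,I_s}},\qquad 0\le s\le3,\qquad I(g)\subset I_j\subset I(g)\cup I(g_1)\cup\dots\cup I(g_s).
\end{equation}
Each term is determined by $g,g_1,\dots,g_s$ and by one of six patterns, which records the substitutions that produced the $g_i$.

Next we record the size of the denominators. Let $(\chi_d)_{d\ge0}$ be the piecewise linear partition of unity on $(0,\infty)$ with nodes $2^{-d}$. Thus $\chi_d$ vanishes on $[0,2^{-d-1}]$, it vanishes on $[2^{1-d},\infty)$ if $d\ge1$, and $\mathrm{Lip}(\chi_d)\le2^{d+1}$.

A \emph{generator $t$ of level $k$} consists of $g\in\cV_k$, a term \eqref{eq:term} and an integer $d(t)\ge0$. As a tree, it is a vertex with main child $g$ and further children $g_1,\dots,g_s$. Its operator is
\begin{equation}\label{eq:gen}
\langle\sigma^F|X(t)|\sigma\rangle=\langle\sigma^F|X(g)|\sigma\rangle\;
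\frac{(-1)^s\,e(g_1)\cdots e(g_s)}{\Delta_{k,I_0}\cdots\Delta_{k,I_s}}\;\chi_{d(t)}\Big(\min_j|\Delta_{k,I_j}|\Big),
\end{equation}
read as zero where the cutoff vanishes. This makes sense for all $\xi$. The operator lives on $I(t)$. It is anti-Hermitian, because $2s+1$ factors change sign under $\sigma\leftrightarrow\sigma^F$. Note that $2^k\le w(t)<2^{k+3}$.

Let $\mathrm{loss}(g)$ be the sum of the labels $d(v)$ over all generator vertices $v$ of a tree $g$, including the root if it is one. We call $t$ a \emph{candidate} if
\begin{equation}\label{eq:cand}
d(t)\le7S+3|I(t)|,
\end{equation}
and \emph{admissible} if in addition
\begin{equation}\label{eq:adm}
\mathrm{loss}(t)\le\lambda w(t).
\end{equation}
We let $\cA_k$ be the set of admissible generators of level $k$, and $A_k=\sum_{t\in\cA_k}X(t)$. So we discard all generators that could be too large. The main task will be to show that, with high probability, the discarded ones are zero.

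\subsection{The next step}

The set $\cG_{k+1}$ consists of $\cG_k\setminus\cV_k$ and of all tuples $(g,t_1,\dots,t_j)$ with $j\ge1$, $g\in\cG_k\setminus\cD_k$ and $t_i\in\cA_k$, such that each $I(t_i)$ meets the union of the preceding intervals. Such a tuple is a \emph{commutator vertex} with $j+1$ children. Its operator is
\[
c\;\ad_{X(t_j)}\cdots\ad_{X(t_1)}X(g),\qquad
c=\begin{cases}j/(j+1)!&g\in\cV_k,\\ 1/j!&g\notin\cV_k.\end{cases}
\]
New diagrams have weight at least $2^{k+1}$, so the property claimed above propagates. Put $\widetilde H_k=D_0+\sum_{g\in\cG_k}X(g)$. Expanding the exponential and using $\frac1{j!}-\frac1{(j+1)!}=\frac j{(j+1)!}$, we find
\begin{equation}\label{eq:step}
[A_k,D_k]=-\sum_{g\in\cV_k}X(g)\quad\Longrightarrow\quad e^{A_k}\widetilde H_ke^{-A_k}=\widetilde H_{k+1}.
\end{equation}
All series converge absolutely by Lemma \ref{lem:norms} below.

\section{Inductive bounds}\label{sec:bounds}

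\subsection{Combinatorics and norms}

We first note some properties of the trees. All vertices below a generator of level $k$ are built from generators of lower level. Hence a tree of weight $w$ has at most $w2^{-k}$ generator vertices of level $k$, and at most $2w$ in total. Since $|I(g)|\le Sw(g)$, a candidate of level $k$ satisfies
\begin{equation}\label{eq:dmax}
d(t)\le2^{k+5}S .
\end{equation}
Finally, every diagram satisfies \eqref{eq:adm}, since its loss is the sum of the losses of its maximal generators.

\begin{lemma}\label{lem:count}
There are at most $2^{4Sw}$ diagrams and candidates of weight $w$, counting all levels together.
\end{lemma}

\begin{proof}
There are at most $w$ leaves, $w$ commutator vertices and $2w$ generator vertices. This allows at most $4^{4w}$ ordered trees, and $7^{4w}$ choices of vertex types and patterns. The sequence of leaves can be chosen in at most $2^w2^{Sw}$ ways. Each label $d$ takes at most $7S+3N+1\le2^{S+3}$ values. The level of a generator is determined by the weight of its main child, and the coefficients $c$ are then determined too. The total is at most $2^{3Sw+27w}\le 2^{4Sw}$.
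\end{proof}

\begin{lemma}\label{lem:norms}
The sum of $\tn{X(g)}e^{\varphi(I(g))}$ over all diagrams and admissible generators of weight $w$ is at most $2^{-2\mu w/3}$. Every denominator is $4$-Lipschitz, and is monotone in one coordinate $\xi_x$ with difference quotients at least $2^{-S-1}$ in modulus.
\end{lemma}

\begin{proof}
We prove by induction on the level that
\begin{equation}\label{eq:single}
\tn{X(g)}\le2^{(6\lambda-\mu)w(g)}e^{-\varphi(I(g))}.
\end{equation}
By Lemma \ref{lem:count} and $\mu\ge30\lambda\ge 30S$, this implies the first claim. If \eqref{eq:single} holds on $\cG_k$, then $\tn{D_{k,I}-D_0}\le2^{-\mu/2}\le2^{-S-2}$. Together with (H2) and (H3), this gives the second claim at level $k$.

Consider $\chi_d(\min_j|y_j|)/(y_0\cdots y_s)$ as a function of $y\in\mathbb R^{s+1}$. It is bounded by $2^{4(d+1)}$ and has Lipschitz constant at most $5\cdot2^{5(d+1)}$. Composed with $4$-Lipschitz denominators, it has $\tn\cdot$-norm at most $2^{5d+10}$. Each difference $e(g_i)$ and each commutator costs a factor $2$. So every generator vertex costs at most $2^{5d+14}$. For $g\in\cA_k\cup\cG_{k+1}$ we obtain
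\[
\tn{X(g)}\le2^{5\,\mathrm{loss}(g)+28w(g)}\prod_{f\text{ leaf of }g}\tn{X(f)} .
\]
Now \eqref{eq:single} follows from \eqref{eq:adm}, (H1) and the subadditivity of $\varphi$.
\end{proof}

\subsection{Probabilistic estimates}

Let $\mathcal F_j$ be the $\sigma$-algebra generated by the first $j$ binary digits of all the $\xi_x$. Given $\mathcal F_j$, the point $\xi$ is uniform in a cube of side $2^{-j}$. By Lemma \ref{lem:norms}, every denominator $\Delta$ therefore satisfies
\begin{equation}\label{eq:wegner}
\Prob(|\Delta|\le\varepsilon\mid\mathcal F_j)\le2^{S+2+j}\varepsilon .
\end{equation}

\begin{lemma}\label{lem:omega1}
With probability at least $1-2^{-2S}$, no denominator vanishes and every generator with $X(t)\ne0$ is a candidate.
\end{lemma}

\begin{proof}
There are at most $4^{|I|}$ denominators for given $k$ and $I$. Apply \eqref{eq:wegner} with $j=0$ and take a union bound over $k\le n$ and $I$. Outside an event of probability $(n+1)N2^{2-5S}\le2^{-2S}$, we get $|\Delta_{k,I}|\ge2^{-6S-3|I|}$ for all $k\le n$.

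For $k>n$ we have $\cD_n\subset\cD_k$, and the diagrams in $\cD_k\setminus\cD_n$ have weight at least $2^n\ge N$. Hence $|\Delta_{k,I}-\Delta_{n,I}|\le2^{-\mu N/2}$. It follows that $|\Delta_{k,I}|\ge2^{-6S-3|I|-1}$ for all $k$. The cutoff in \eqref{eq:gen} then vanishes unless \eqref{eq:cand} holds.
\end{proof}

To treat several denominators at once, we must know at which configurations they are evaluated. Let $t$ be a candidate of weight $w$, and fix $\sigma$ on $I(t)$. In $\langle\sigma^{F(t)}|X(t)|\sigma\rangle$, expand every commutator and every difference $e(\cdot)$ into its two terms, at all depths. This gives at most $2^w$ products. Each product assigns a configuration $\sigma_v$ to each generator vertex $v$, namely the one on which $X(v)$ acts. We call such an assignment a \emph{realization} of $t$.

The list of realizations does not depend on $\xi$, and a realization restricts to a realization of each generator inside $t$. If $X(t)\neq0$ at some $\xi$, then one realization is \emph{active} at $\xi$, meaning that the cutoffs of all its vertices are nonzero. In an active realization, each vertex $v$ with $d(v)\ge1$ has a denominator $\Delta_v$ with
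\begin{equation}\label{eq:small}
|\Delta_v|\le2^{1-d(v)} .
\end{equation}

Call a generator vertex $v$ of level $k$ \emph{large} if $k\ge q$ and $d(v)\ge2^{k-q+7}S$. Call a family of large vertices \emph{separated} if their levels are congruent modulo $q$ and those of equal level have disjoint intervals.

\begin{lemma}\label{lem:omega2}
With probability at least $1-2^{1-2S}$, the following holds. For every candidate $t$ with an active realization, and every separated family $\mathcal N$ of vertices of $t$,
\[
\sum_{v\in\mathcal N}d(v)\le16\,Sw(t).
\]
\end{lemma}

\begin{proof}
Fix $t$, a realization, a separated family $\mathcal N$, and one denominator $\Delta_v$ for each $v\in\mathcal N$. We claim that
\begin{equation}\label{eq:joint}
\Prob\big(\eqref{eq:small}\text{ holds for all }v\in\mathcal N\big)\le\prod_{v\in\mathcal N}2^{-d(v)/2}.
\end{equation}
Put $j_k=2^{k+5}S$, and let $\xi^{(k)}$ be $\xi$ truncated after $j_k$ digits. For $v$ of level $k$ we have $d(v)\le j_k$ by \eqref{eq:dmax}. Define
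\[
E_v=\{|\Delta_v(\xi^{(k)})|\le6\cdot2^{-d(v)}\}\in\mathcal F_{j_k}.
\]
Since $\Delta_v$ is $4$-Lipschitz, \eqref{eq:small} implies $E_v$, and $E_v$ implies $|\Delta_v(\xi)|\le10\cdot2^{-d(v)}$. Since $v$ is large, both $j_{k-q}$ and $S+6$ are at most $d(v)/4$. So \eqref{eq:wegner} gives
\[
\Prob(E_v\mid\mathcal F_{j_{k-q}})\le2^{S+6+j_{k-q}-d(v)}\le2^{-d(v)/2}.
\]
The events $E_v$ of level $k$ depend on disjoint sets of coordinates, so they are independent given $\mathcal F_{j_{k-q}}$. The events of lower level belong to $\mathcal F_{j_{k-q}}$. Conditioning successively, from the highest level down, proves \eqref{eq:joint}.

For weight $w$ there are at most $2^{4Sw}$ candidates. Each has at most $2^{Sw}2^w$ realizations, and there are at most $5^{2w}$ choices of $\mathcal N$ and of the $\Delta_v$. This makes at most $2^{6Sw}$ choices. By \eqref{eq:joint}, each choice that violates the asserted bound has probability at most $2^{-8Sw}$. Summing over $w\ge 1$ proves the lemma.
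\end{proof}

\subsection{The total loss}

\begin{lemma}\label{lem:loss}
On the event of Lemma \ref{lem:omega2}, every candidate $t$ with $X(t)\ne0$ is admissible.
\end{lemma}

\begin{proof}
Fix an active realization and put $w=w(t)$. Recall that there are at most $w2^{-k}$ generator vertices of level $k$. We split these vertices into four groups.

\emph{Levels $k\ge n$.} Here $d(v)\le7S+3N\le10S2^n$, so the contribution to the loss is at most $20Sw$.

\emph{Vertices of level $k<n$ that are not large.} By \eqref{eq:dmax} and the definition of large vertices, they contribute at most $32qSw+n2^{7-q}Sw\le(32q+128)Sw$.

To handle the rest, we introduce cuts of the tree. For $k\ge-1$, let $\Pi_k$ consist of the maximal generator vertices of level at most $k$, together with the leaves that lie below none of them. Put $y_k=\sum_{v\in\Pi_k}|I(v)|$. The interval of a vertex is the union of the intervals of its children. Hence $y_k$ is non-increasing in $k$, and $y_{-1}\le Sw$.

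Divide the levels $0,\dots,n-1$ into at most $\omega$ bands $(k_1,k_2]$, each with at most $\omega$ levels. Consider a band, a generator $u\in\Pi_{k_2}$ and a level $k$ in the band. Among the vertices of level $k$ in the subtree $u$, \emph{select} a minimal family whose intervals have the same union as those of all of them. Order the selected intervals by their left endpoints and colour them alternately with two colours. By minimality, intervals of the same colour are disjoint.

\emph{Selected large vertices.} For a given band and a given $u$, these form $2q$ separated families, one for each colour and each residue modulo $q$. Lemma \ref{lem:omega2}, applied to $u$, bounds the contribution of each family by $16Sw(u)$. In each band $\sum_uw(u)\le w$. The total is therefore at most $32\,\omega qSw$.

\emph{Unselected vertices.} Every vertex of level $k$ belongs to $\Pi_k$. After deleting the unselected ones, the elements of $\Pi_k$ in $u$ still cover $I(u)$. So the unselected intervals of level $k$ in $u$ have total length at most
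\[
\sum_{v\in\Pi_k,\ v\text{ in }u}|I(v)|-|I(u)| .
\]
Summed over $u$, this is $y_k-y_{k_2}\le y_{k_1}-y_{k_2}$. Summing over the levels in the band and then over the bands gives at most $\omega y_{-1}\le\omega Sw$. By \eqref{eq:cand}, the unselected vertices contribute at most $(14+3\omega)Sw$.

Altogether, $\mathrm{loss}(t)\le(32\omega q+3\omega+32q+162)Sw\le\lambda w$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:newton}]
The events of Lemmas \ref{lem:omega1} and \ref{lem:omega2} hold together with probability at least $1-2^{-S}$. On them, no denominator vanishes and every generator outside $\cA_k$ has $X(t)=0$. Since $\sum_d\chi_d=1$, the operator $A_k$ is then the sum of the solutions \eqref{eq:elim} over $g\in\cV_k$. Thus \eqref{eq:step} applies for every $k$. Lemma \ref{lem:norms} gives the stated bound on the generators, and hence the convergence of $e^{A_k}\cdots e^{A_0}$. It also shows that the off-diagonal part of $\widetilde H_k$, which contains only weights $w\ge2^k$, tends to zero.
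\end{proof}

\section{Treatment of resonant regions}\label{sec:blocks}

We return to $H$, with $N\le L_*$. From now on $J$ is small. Constants $C$ and terms $o(1)$, as $J\to0$, depend only on $R$ and $\beta$. We set
\begin{equation}
n_*=\lfloor m^{9/10}\rfloor,\quad\ell=n_*R,\quad r=\lfloor\tfrac1{10}\log m\rfloor,\quad x_0=30\ell r,\quad\delta=J^\beta,\quad\gamma=e^{-m^{5/4}} .
\end{equation}
Since $x_0=o(m)$, any factor $C^{x_0}$ is $J^{-o(1)}$. Note also that $L_*$ is larger than any fixed power of $1/J$ and smaller than any fixed power of $1/\gamma$.

\subsection{Resonances and blocks}

Call a nonzero $\eta\in\{-1,0,1\}^N$ \emph{short} if its support lies in an interval of $\ell$ sites. We define $\fR$ as the set of sites $i$ for which some short $\eta$, supported within distance $2x_0$ of $i$, satisfies $|\eta\cdot h|\le2\delta$. Then
\[
\Prob(i\in\fR)\le(4x_0+1)3^\ell\,4\delta\le J^{3\beta/4},
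\]
as claimed in Theorem \ref{thm:finite}.

Tile $[0,1]^N$ by cubes $\cC$ of side $\delta_1=1/\lceil J^{-(1+\beta)/2}\rceil$. Given $\cC$, with centre $h^\circ$, call a short $\eta$ \emph{resonant} if $|\eta\cdot h^\circ|<\delta$. In that case $|\eta\cdot h|\le2\delta$ on $\cC$. Call $\cC$ \emph{sparse} if, for every interval of at most $m$ sites, the resonant vectors supported in it span a space of dimension less than $r$.

Any $r$ independent integer vectors have an $r\times r$ minor of modulus at least $1$. So the probability that they all satisfy $|\eta\cdot h|\le2\delta$ is at most $(4\delta)^r$. Hence
\begin{equation}\label{eq:sparse}
\Prob(h\text{ is not in a sparse cube})\le N(4\delta\,m3^\ell)^r\le L_*^{-3/2+o(1)} .
\end{equation}

Fix a sparse cube. Take the union of the supports of the resonant vectors, and link two of its sites if their distance is at most $2\ell$. A \emph{block} $T$ is the smallest interval containing a connected component. Let $T^+$ be its $\ell$-fattening in $[1,N]$. The sets $T^+$ are disjoint, and we write $\cB$ for their union. Every site within distance $x_0$ of $\cB$ belongs to $\fR$. We claim that
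\begin{equation}\label{eq:density}
|I\cap\cB|\le3\ell r=x_0/10\qquad\text{for every interval }I\text{ with }|I|\le x_0 .
\end{equation}
Indeed, each site of $I\cap\cB$ is within distance $\ell$ of the support of a resonant vector. These vectors are supported in an interval of $x_0+4\ell\le m$ sites. Their supports are covered by those of a basis chosen among them, which has fewer than $r$ elements. This proves \eqref{eq:density}. In particular, $|T^+|\le3\ell r$.

\subsection{Perturbative transformation}

We first remove the non-resonant transitions up to order $n_*$. This follows \cite{DHMP}, with two changes: we eliminate individual matrix elements rather than whole local terms, and we allow complex fields. Let
\[
\cP=\{h\in\mathbb C^N:\ |h_x-h^\circ_x|\le\delta/(2\ell)\text{ for all }x\}.
\]
On $\cP$, every short non-resonant $\eta$ satisfies $|2\eta\cdot h|\ge\delta$.

A \emph{local sum of order $j$} is a sum $\Phi=\sum_I\Phi_I$ over intervals with $|I|\le jR$, where $\Phi_I$ is supported in $I$, is holomorphic on $\cP$ and depends only on $(h_x)_{x\in I}$. Put $|\Phi|=\max_x\sum_{I\ni x}\sup_\cP\|\Phi_I\|$. We assign the commutator of two overlapping terms to the union of their intervals. For local sums of orders $j$ and $j'$ this gives
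\begin{equation}\label{eq:comm}
|[\Phi,\Phi']|\le2(j+j')R\,|\Phi|\,|\Phi'| .
\end{equation}
The perturbation $V$ has order $1$, and $|V|\le R$.

We look for $B=\sum_{j\le n_*}J^jB_j$, and set $B_j=0$ for $j>n_*$. The term of order $j$ in $e^BHe^{-B}$ is $J^j([B_j,H_0]+G_j)$, where
\[
G_j=\sum_{k\ge0}\frac1{k!}\sum_{j_1+\dots+j_k=j-1}\ad_{B_{j_k}}\cdots\ad_{B_{j_1}}V
+\sum_{k\ge2}\frac1{k!}\sum_{j_1+\dots+j_k=j}\ad_{B_{j_k}}\cdots\ad_{B_{j_2}}[B_{j_1},H_0].
\]
For $j\le n_*$, let $G^{\rm nr}_{j,I}$ retain those matrix elements $\langle\sigma'|G_{j,I}|\sigma\rangle$ for which $\eta=(\sigma'-\sigma)/2$ is nonzero and non-resonant. Define $B_{j,I}$ by dividing them by $2\eta\cdot h$. Then $[B_j,H_0]=-G_j^{\rm nr}$, and $B_j$ is anti-Hermitian for real $h$. Comparison with the Hilbert--Schmidt norm on $I$ gives
\[
|G_j^{\rm nr}|,\ |G_j-G_j^{\rm nr}|\le2^\ell|G_j|,\qquad|B_j|\le2^\ell\delta^{-1}|G_j| .
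\]

Put $\alpha=R2^\ell/\delta$ and $\Gamma=2^{\ell+1}\alpha(2e^{2R})^{n_*}=J^{-\beta-o(1)}$. Let $j\ge2$, and suppose that $|G_{j'}|\le R\Gamma^{j'-1}$ for all $j'<j$ with $j'\le n_*$. Then $|B_{j'}|\le\alpha\Gamma^{j'-1}$. We use \eqref{eq:comm}, the bound $2^j$ on the number of compositions, and $\sum_k(2Rj)^k/k!=e^{2Rj}$. This gives
\[
|G_j|\le2\cdot2^\ell\,\frac\alpha\Gamma\,(2e^{2R})^j\,R\Gamma^{j-1}=(2e^{2R})^{j-n_*}R\Gamma^{j-1}.
\]
So the inductive hypothesis holds for all $j\le n_*$. With $\theta=2e^{2R}J\Gamma=J^{1-\beta-o(1)}$, we obtain
\begin{equation}\label{eq:normal}
e^BHe^{-B}=H_0+Y+\sum_{j>n_*}J^jG_j,\qquad |Y|\le J^{1-o(1)},\quad J^j|G_j|\le\theta^j,\quad J^j|B_j|\le(J\Gamma)^j .
\end{equation}
Here $Y=\sum_{j\le n_*}J^j(G_j-G_j^{\rm nr})=\sum_{|I|\le\ell}Y_I$ contains only diagonal and resonant matrix elements. On the concentric polydisc of half the radius, Cauchy's estimate bounds each derivative in $h$ at the cost of a factor $C\ell/\delta=J^{-\beta-o(1)}$.

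\subsection{Gaps and slopes in a block}

For each block put
\[
\cE_T=\sum_{x\in T}h_xZ_x+\sum_{I\cap T\ne\emptyset}Y_I .
\]
This operator is supported in $T^+$ and depends only on the fields there. The terms $Y_I$ that meet no block are diagonal.

Call two configurations on $T^+$ equivalent if their difference lies in the span of the resonant vectors supported in $T$. Equivalent configurations agree outside $T$, and $\cE_T$ leaves the span of each class invariant. A point of an affine space of dimension less than $r$ is determined by $r$ suitable coordinates. Hence each class has at most $2^r$ elements.

Define $u\in\mathbb R^N$ by $u_x=2^{\min T-x-1}$ for $x\in T$, and $u_x=0$ otherwise. Then $\sum_xu_x\le1$, and $|u\cdot(\sigma-\sigma')|\ge2^{1-|T|}$ whenever $\sigma,\sigma'$ differ on $T$.

\begin{lemma}\label{lem:gaps}
Outside a subset of $\cC$ of relative measure $J^{-2}L_*^{-2}$, the following holds. Let $T$ be a block, and let $\cK,\cK'$ be two classes, possibly equal, that agree on $T^+\setminus T$. Then the eigenvalues $E_a$ of $\cE_T$ on the span of $\cK\cup\cK'$ satisfy
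\[
|E_a-E_b|\ge\gamma,\qquad|u\cdot\nabla_h(E_a-E_b)|\ge\gamma\qquad(a\ne b).
\]
\end{lemma}

The proof uses a Cartan estimate, which we prove in the Appendix.

\begin{lemma}\label{lem:cartan}
Let $\Phi$ be holomorphic on the unit disc, with $|\Phi|\le1$. Suppose that $|\Phi(z_0)|\ge e^{-Q}$, where $|z_0|\le s\le1/16$. Then there are points $z_1,\dots,z_k$, with $k\le4Q/\log(1/s)$, such that $|\Phi(z)|\ge e^{-9Q}\prod_j(|z-z_j|/2)$ for $|z|\le s$.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{lem:gaps}]
Fix $T,\cK,\cK'$ and $h\in\cC$. For $|z|\le\delta/(4\ell)$, let $K(z)$ be the restriction of $\cE_T(h+zu)$ to the span of $\cK\cup\cK'$. Its dimension is $d\le2^{r+1}$, and $\|K\|\le m$, $\|\partial_zK\|\le2$. Put $P(E,z)=\det(E-K(z))$ and
\[
\Phi(z)=\prod_{a\ne b}\Big(\partial_zP(E_b,z)\,\partial_EP(E_a,z)-\partial_zP(E_a,z)\,\partial_EP(E_b,z)\Big),
\]
where $E_1,\dots,E_d$ are the eigenvalues of $K(z)$ with multiplicity. This expression is symmetric in the eigenvalues, so it is holomorphic in $z$. It vanishes when there is a multiple eigenvalue. When the spectrum is simple, implicit differentiation gives
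\begin{equation}\label{eq:factors}
\Phi=\prod_{a\ne b}\Big[(E_a'-E_b')\prod_{c\ne a}(E_a-E_c)\prod_{c\ne b}(E_b-E_c)\Big],\qquad E_a'=\partial_zE_a .
\end{equation}
This is a product of at most $2d^3$ gaps and differences of slopes.

\emph{Upper bound.} At an eigenvalue, $|\partial_EP|\le(2m)^{d-1}$. Jacobi's formula gives $|\partial_zP|\le2d(2m)^{d-1}$ there. Hence $|\Phi|\le e^{md^3}$ on the whole disc.

\emph{Lower bound at one point.} The matrix $K(z)$ differs by $J^{1-o(1)}$ in norm from the diagonal matrix with entries $\sum_{x\in T}\sigma_x(h_x+zu_x)$. For $|z-\iu\delta_1|\le\delta_1/2$, the imaginary parts of these entries are separated by at least $\delta_12^{-|T|}=J^{(1+\beta)/2+o(1)}$. So on this small disc the eigenvalues are simple and holomorphic, and each is within $J^{1-o(1)}$ of its own diagonal entry. By Cauchy's estimate, each $E_a'(\iu\delta_1)$ is within $J^{(1-\beta)/2-o(1)}$ of the corresponding $u\cdot\sigma$. Therefore every factor in \eqref{eq:factors} has modulus at least $J$ at $z=\iu\delta_1$, and $|\Phi(\iu\delta_1)|\ge e^{-2md^3}$.

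\emph{Lower bound at most real points.} The line $h+\mathbb Ru$ meets $\cC$ only for $|z|\le2\delta_1$. Rescale the disc to radius $1$ and apply Lemma \ref{lem:cartan} to $e^{-md^3}\Phi$, with
\[
Q=3md^3,\qquad s=8\ell\delta_1/\delta=J^{(1-\beta)/2-o(1)} .
\]
We get $k\le Cd^3$. Outside a set of real $z$ of measure at most $2kL_*^{-3}$, we then have
\[
|\Phi(z)|\ge e^{-9Q}(L_*^{-3}/2)^k\ge\exp(-Cd^3m\log m).
\]
For such $z$ the spectrum is simple, and every factor in \eqref{eq:factors} has modulus at most $2m$. Since $d^3\le8m^{0.21}$, every factor has modulus at least $\gamma$.

Finally, project $\cC$ along $u$ onto a hyperplane on which $h_{\min T}$ is constant. The projection has measure at most $2^{|T|}\delta_1^{N-1}$. By Fubini's theorem, the excluded part of $\cC$ has relative measure at most $2^{|T|}kL_*^{-3}/\delta_1\le J^{-1}L_*^{-3}$. It remains to sum over at most $N$ blocks and at most $4^{|T^+|}$ pairs of classes.
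\end{proof}

\subsection{Reduction to the abstract form}

Subdivide $\cC$ into cubes $\cQ$ of side $\delta_2\in[\gamma^4/2,\gamma^4]$. Call $\cQ$ \emph{good} if it contains a point $h^*$ at which the conclusion of Lemma \ref{lem:gaps} holds. Fix a good cube.

On $\cQ$, the operator $\cE_T$ depends on at most $m$ variables. Its first derivatives are bounded by $2$ and its second derivatives by $J^{-1}$. So the gaps of Lemma \ref{lem:gaps} stay above $\gamma/2$ on $\cQ$. By perturbation theory for simple eigenvalues, the eigenprojections $P_a(h)$ within each class have first derivatives at most $C/\gamma$, and the eigenvalues have second derivatives at most $\gamma^{-2}$.

Choose unit eigenvectors at $h^*$, and extend them to $\cQ$ by applying $P_a(h)$ and normalizing. Label the eigenvectors of each class by the configurations in that class. This gives a unitary $U_T$ for which $U_T\cE_TU_T^*$ is diagonal. It is supported in $T^+$, depends only on the fields in $T^+$, commutes with $Z_x$ for $x\notin T$, and satisfies $\|\partial_{h_x}U_T\|\le\gamma^{-2}$. With $U_\cB=\prod_TU_T$, \eqref{eq:normal} becomes
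\begin{align*}
\widetilde H&:=U_\cB e^BHe^{-B}U_\cB^*=D_0+\sum_{j>n_*}\sum_IJ^jU_\cB G_{j,I}U_\cB^*,\\
D_0&:=\sum_TU_T\cE_TU_T^*+\sum_{x\text{ in no block}}h_xZ_x+\sum_{I\text{ meets no block}}Y_I .
\end{align*}

Identify $\cQ$ with $[0,1]^N$ by $h=\mathrm{const}+\delta_2\xi$. We check the hypotheses of Proposition \ref{prop:newton} with
\[
n=\lceil\log_2L_*\rceil,\quad S=\lceil m^{1.3}\rceil,\quad\mu=\frac{1-\beta}{20}\,mn_*,\quad\varphi(I)=\kappa'|I\setminus\cB|,\quad\kappa'=\frac{3(1-\beta)}{10R}\,m .
\]
We have $\lambda=m^{1.8+o(1)}$ and $\mu=m^{1.9+o(1)}$, so $\mu\ge30\lambda$.

\emph{(H1).} Decompose $J^jU_\cB G_{j,I}U_\cB^*$ into its components with a definite flip set $F$. Taking such a component is a signed average of conjugations by products of the $Z_x$. It therefore preserves Hermiticity and does not increase norms. Only those $U_T$ with $T^+\cap I\ne\emptyset$ act, so $F$ is contained in the union of $I$ and these blocks $T$.

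The leaves are the triples $f=(j,I,F)$ with such $F$. We let $w(f)=\lfloor j/n_*\rfloor$. We let $I(f)$ be the union of the $\ell$-fattening of $I$ in $[1,N]$ and of the sets $T^+$ that meet $I$. Then $|I(f)|\le jR+2\ell+6\ell r\le x_0w(f)$, and there are at most $n_*N^22^{x_0w}\le2^{Sw}$ leaves of weight $w$. Since $N\delta_2\gamma^{-2}=o(1)$, we have $\tn{X(f)}\le2\theta^j$. Moreover,
\[
\varphi(I(f))\le\kappa'(jR+2\ell)\le\tfrac9{10}(1-\beta)mj .
\]
As $\theta=J^{1-\beta-o(1)}$, it follows that $\tn{X(f)}e^{\varphi(I(f))}\le J^{(1-\beta)j/20}\le2^{-\mu w(f)}$.

\emph{(H2).} The terms of $D_0$ live on the intervals $T^+$, $\{x\}$ and $I$ displayed above. Those that meet $F(f)$ lie in $I(f)$, by the definition of $I(f)$. Also $\mathrm{Lip}(D_0)\le3N\delta_2\le1$.

\emph{(H3).} Suppose first that $\sigma_x\neq\sigma'_x$ at a site $x$ that is in no block. The terms $Y_I$ have small derivatives. By the Hellmann--Feynman formula, so do the eigenvalues of the $\cE_T$, as functions of this $h_x$. Hence
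\[
|\partial_{h_x}(D_0(\sigma')-D_0(\sigma))|\ge2-J^{1-\beta-o(1)} .
\]
Otherwise $\sigma$ and $\sigma'$ differ only inside blocks. Choose a block $T$ on which they differ. The only part of $D_0(\sigma')-D_0(\sigma)$ that depends on the fields in $T$ is a difference $E_a-E_b$ of the kind in Lemma \ref{lem:gaps}. Since $\sum_xu_x\le1$, some $x\in T$ has $|\partial_{h_x}(E_a-E_b)|\ge\gamma$ at $h^*$. By the bound on second derivatives, this derivative has modulus at least $\gamma/2$ throughout $\cQ$. In both cases the derivative in $\xi_x$ has modulus at least $\gamma\delta_2/2\ge2^{-S}$.

\section{Conclusion of the proof}\label{sec:conclusion}

\subsection{Proof of Theorem \ref{thm:finite}}

Conditionally on $h\in\cQ$, the point $\xi$ is uniform. We combine \eqref{eq:sparse}, Lemma \ref{lem:gaps} and Proposition \ref{prop:newton}. Outside an event of probability
\[
L_*^{-3/2+o(1)}+J^{-2}L_*^{-2}+2^{-S}\le1/L_*,
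\]
the unitary $U=\widetilde UU_\cB e^B$ diagonalizes $H$. This is item 1.

For locality, fix an interval $I_0$ with $|I_0|\le R$. For intervals $I\supset I_0$ put $\nu(I)=|I\setminus(\cB\cup I_0)|$, and define
\[
\|O\|_\rho=\min\Big\{\sum_{I\supset I_0}\|O_I\|e^{\rho\nu(I)}:\ O=\sum_{I\supset I_0}O_I,\ O_I\text{ supported in }I\Big\}.
\]
Let $0\le\rho\le\kappa'$. We consider the three factors of $U$, and their inverses, in turn.

Conjugation by $U_\cB$ enlarges intervals only by sites of $\cB$, so it does not increase $\|\cdot\|_\rho$. Next, $\|[X(t),O]\|_\rho\le2\|X(t)\|e^{\varphi(I(t))}\|O\|_\rho$. So conjugation by $\widetilde U$ increases the norm by a factor at most $\exp(2^{1-\mu/2})$.

Finally, consider the part of order $j\ge1$ in $e^{\pm\ad_B}O_I$. It consists of terms that extend $I$ by at most $jR$ sites. By \eqref{eq:normal}, their norms add up to at most
\[
2^j\sum_k\frac{(2|I|+2jR)^k}{k!}(J\Gamma)^j\|O_I\|=e^{2|I|}\theta^j\|O_I\| .
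\]
By \eqref{eq:density}, every interval satisfies $|I\cap\cB|\le(|I|+x_0)/10$. Hence $|I|\le2\nu(I)+2R+x_0$, and $e^{2|I|}\le J^{-o(1)}e^{4\nu(I)}$. Since $\theta e^{\kappa'R}\le J^{2(1-\beta)/3}$, we get
\[
\|e^{\pm\ad_B}O\|_{\kappa'-4}\le(1+o(1))\|O\|_{\kappa'} .
\]

Altogether, for $O$ supported in $I_0$, both $UOU^*$ and $U^*OU$ have $\|\cdot\|_{\kappa'-4}$-norm at most $2\|O\|$. Suppose that $I$ reaches distance $y\ge1$ from the $x_0$-fattening of $I_0$. Then \eqref{eq:density} gives $\nu(I)\ge y+x_0-(y+2x_0)/10\ge0.9y$. As $0.9(\kappa'-4)\ge\kappa$, grouping the terms according to $y$ proves item 3.

If $I_0=\{i\}$ with $i\notin\fR$, there is no site of $\cB$ within distance $x_0$ of $i$. By \eqref{eq:density}, an interval that reaches distance $y$ from $i$ then has $\nu(I)\ge0.9y$. This gives the first part of item 2. Moreover, $U_\cB$ commutes with $Z_i$, so
\[
\|\tau_i-Z_i\|\le2\|\widetilde U-1\|+\|[B,Z_i]\|\le2^{1-\mu/2}+4J\Gamma\le J^{(1-\beta)/2}.\qquad\qed
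\]

\subsection{Proof of Theorem \ref{thm:quasi}}\label{sec:glue}

We cut the chain into boxes, diagonalize each box, and then repair the junctions. Constants may now depend on $p$.

\emph{Boxes.} Put $N_0=L^{p+2}\le L_*$, and cut the chain between $x$ and $x+1$ whenever $x\equiv\lfloor N_0h_1\rfloor$ modulo $N_0$. The random shift makes it unlikely that a given site is near a cut. For an interval $\Lambda$, let $H_\Lambda$ contain the fields in $\Lambda$ and those $JV_j$ for which $[j,j+R-1]\cap[1,N]\subset\Lambda$. Call a box $\Lambda$ \emph{good} if the event of Theorem \ref{thm:finite} holds for $H_\Lambda$, and \emph{bad} otherwise. Let $U_\Lambda$ be the corresponding unitary for good boxes, and $U_\Lambda=1$ for bad ones. Put $U_0=\bigotimes_\Lambda U_\Lambda$. Let $\cZ$ consist of the bad boxes and of the $L$ sites on either side of each cut.

\emph{Truncation.} Let $\diag$ denote the diagonal part of an operator. It does not increase norms or supports. In a good box, write $H_\Lambda=\sum_jH_j$, where $H_j$ is $h_jZ_j$ plus $JV_j$ if the latter is present. Then
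\[
U_\Lambda H_\Lambda U_\Lambda^*=\sum_j\diag(U_\Lambda H_jU_\Lambda^*).
\]
By item 3 of Theorem \ref{thm:finite}, each summand is within $Ce^{-\kappa L/2}$ of a real diagonal operator supported in $\Lambda$, within distance $L$ of $j$.

A term $V_j$ that crosses a cut is a combination of at most $4^R$ products of Pauli strings on the two sides. So $U_0V_jU_0^*$ is within $Ce^{-\kappa L/2}$ of a Hermitian operator supported on the $2L$ sites around the cut. We conclude that
\[
U_0HU_0^*=H'+\delta H .
\]
Each term of $H'$ is either diagonal with diameter at most $2L$, or supported in a connected component of $\cZ$. Each term of $\delta H$ has norm at most $Ce^{-\kappa L/2}$ and is supported in one box or in two adjacent boxes. At most $CN_0$ terms of $\delta H$ meet any given box.

\emph{Junctions.} Distinct components $Q$ of $\cZ$ are separated by at least $N_0-2L>4L$ sites, so their $2L$-fattenings $Q^+$ are disjoint. The sum of the terms of $H'$ that meet $Q$ is supported in $Q^+$ and commutes with $Z_x$ for $x\notin Q$. It is therefore diagonalized by a unitary $U_Q$ with the same two properties. The unitary $U_1=\prod_QU_Q$ diagonalizes $H'$. We put $U=U_1U_0$ and $\tau_i=U^*Z_iU$, which gives item 1.

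\emph{Locality.} If $i\notin\cZ$, then $\tau_i=U_\Lambda^*Z_iU_\Lambda$ for the box $\Lambda\ni i$. We put $M_i=\{i\}$ if $i\notin\fR$, and $M_i=[i-x_0,i+x_0]$ otherwise. Here $\fR$ is defined for the whole chain as in Section \ref{sec:blocks}, and it contains the resonant set of $\Lambda$. Item 2 then follows from Theorem \ref{thm:finite}.

If $i\in Q$, let $M_i$ be the $(x_0+1)$-fattening of $Q^+$. The operator $\tau_i'=U_1^*Z_iU_1$ is supported in $Q^+$. Let $O_x$ be a unitary at a site $x$ whose distance from $Q^+$ is $y>x_0$. By item 3 of Theorem \ref{thm:finite},
\[
\|[\tau_i,O_x]\|=\|[\tau_i',U_0O_xU_0^*]\|\le5e^{-\kappa(y-x_0)} .
\]
As in \cite{BHV}, we average $\tau_i$ over conjugation by on-site unitaries at all sites outside the $y$-fattening of $M_i$. This changes $\tau_i$ by at most $11e^{-\kappa(y+2)}$. Telescoping in $y$ shows that $\tau_i$ is $(2,\kappa)$-quasi-local around $M_i$.

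\emph{Conservation.} For every $i$, the operator $U_1^*Z_iU_1$ commutes with $H'$ and is supported in $M_i$. Hence
\[
\|[H,\tau_i]\|=\|[\delta H,U_1^*Z_iU_1]\|\le C|M_i|N_0e^{-\kappa L/2}\le|M_i|e^{-L}.
\]

\emph{Probabilities.} The site $i$ is among the $2L$ sites around a cut with probability at most $2L/N_0$. If the component of $i$ in $\cZ$ contains $b$ bad boxes, then $|M_i|\le bN_0+7L$. If $b\ge k\ge1$, there are $k$ consecutive bad boxes, one of which is the box of $i$ or a neighbour of it. For each \emph{fixed} shift, the boxes are bad independently, with probabilities at most $1/L_*$. A union bound over the shifts gives $\Prob(b\ge k)\le N_0(k+2)L_*^{-k}$. Therefore
\[
\mathbb E(|M_i|-1)^p\le m^pJ^{3\beta/4}+(7L)^p\frac{2L}{N_0}+\sum_{k\ge1}(8kN_0)^pN_0(k+2)L_*^{-k}\le m^pJ^{3\beta/4}+\frac CL\le J^{\beta/2}.
\]
Similarly, $\Prob(|M_i|>m)\le\Prob(i\in\cZ)\le2L/N_0+3N_0/L_*\le1/L$. \qed

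\subsection{Proof of Theorem \ref{thm:current}}

Let $\Lambda$ be the set of sites within distance $L_*/3$ of $i_*$, and assume the event of Theorem \ref{thm:finite} for $H_\Lambda=\sum_{j\in\Lambda}H_j$. The operators $\bar H_j=U^*\diag(UH_jU^*)U$ commute with $H_\Lambda$ and add up to $H_\Lambda$. Put
\begin{equation}\label{eq:O}
O=\sum_{j\le i_*}(H_j-\bar H_j)=-\sum_{j>i_*}(H_j-\bar H_j).
\end{equation}
The current involves only terms near $i_*$, so $J_E=\iu[H_\Lambda,O]$.

Let $\Pi$ be the contraction that retains the matrix elements flipping no spin to the right of $i_*$. The two expressions in \eqref{eq:O} give
\[
UOU^*=\sum_{j\le i_*}(1-\Pi)(UH_jU^*)-\sum_{j>i_*}(\Pi-\diag)(UH_jU^*).
\]
The map $1-\Pi$ annihilates operators supported in $[1,i_*]$, and $\Pi-\diag$ annihilates those supported in $(i_*,N]$. By item 3 of Theorem \ref{thm:finite}, the $j$-th summand has norm at most $C\min(1,e^{-\kappa(|j-i_*|-x_0-R)})$. Hence $\|O\|\le C(x_0+R)\le m$.

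Only the terms $V_j$ that cross an end of $\Lambda$ contribute to $[H-H_\Lambda,O]$. Expand them in Pauli strings. At the left end use the second expression in \eqref{eq:O}, and at the right end use the first. If $O'$ is the part in $\Lambda$ of such a string and $j$ is on the far side of $i_*$, then $[H_j,O']=0$ and
\[
\|[\bar H_j,O']\|=\|[\diag(UH_jU^*),UO'U^*]\|\le Ce^{-\kappa L_*/10}.
\]
Thus $\|J_E-\iu[H,O]\|\le CL_*e^{-\kappa L_*/10}\le e^{-L_*}$. \qed

\section*{Appendix}

We prove Lemma \ref{lem:cartan}. Let $z_1,\dots,z_k$ be the zeros of $\Phi$ in $|z|<\sqrt s$, with multiplicity. Put $b_j(z)=(z-z_j)/(1-\bar z_jz)$ and $\Psi=\Phi/\prod_jb_j$. By the maximum principle, $|\Psi|\le1$ on the unit disc. Since $|b_j(z_0)|\le2\sqrt s\le s^{1/4}$, we get $e^{-Q}\le s^{k/4}$, which is the bound on $k$.

The function $-\log|\Psi|$ is non-negative and harmonic in $|z|<\sqrt s$, and it is at most $Q$ at $z_0$. Since $s\le\sqrt s/2$, Harnack's inequality shows that it is at most $9Q$ for $|z|\le s$. Together with $|b_j(z)|\ge|z-z_j|/2$, this proves the lemma. \qed

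\end{document}
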